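\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=1in,bottom=1in,left=.75in,right=.75in]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\Q{\mathcal{Q}}
\def\cE{\mathcal{E}}
\def\IG{\mathrm{IG}}
\def\Ent{\mathrm{Ent}}
\def\Var{\mathrm{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{A sharp metal--insulator transition for the Vertex Reinforced Jump Process
and its random Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the conductance of a large annulus of $\Z^d$, $d\ge3$, for the random Schr\"odinger
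operator that represents the Vertex Reinforced Jump Process (VRJP) and the $H^{2|2}$ sigma model.
We prove that it has a sharp threshold $W_*$. Below $W_*$, the conductance and the mixing field
decay exponentially. Above $W_*$, the conductance tends to infinity and is self-averaging.
Hence there is no critical phase with finite conductance, in agreement with the scaling theory of
localization. The proof rests on a logarithmic Sobolev inequality for the mixing measure, with a
constant that does not depend on the graph. We do not prove that $W_*$ equals the recurrence
threshold $W_c$, but we show that it does unless the conductance diverges at $W_c$ itself.
\end{abstract}

\section{Introduction}

This paper proves that the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng \cite{STZ}
passes from exponential localization to diverging conductance at a single value of its parameter.

The operator represents both the Vertex Reinforced Jump Process (VRJP) and the supersymmetric
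$H^{2|2}$ sigma model \cite{ST}. Much of the interest in these models comes from the Anderson
transition; see \cite{DSZ}, and \cite{S26} for a conjectured comparison with the Anderson model.
The scaling theory of localization \cite{AALR} describes that transition through the conductance
of a sample of size $L$. It predicts that, in dimension $d\ge3$, the conductance is exponentially
small on one side of a critical point and diverges on the other. Whether some models have a third,
critical phase in between is still discussed, see \cite{AZ}.

For the VRJP on $\Z^d$ with constant weight $W$, the two extreme regimes are understood. The mixing
field decays exponentially for small $W$ (Disertori and Spencer \cite{DS}, see also
\cite{ST,ACK,CZ}). Its fluctuations are bounded for large $W$ when $d\ge3$ (Disertori, Spencer and
Zirnbauer \cite{DSZ}). Poudevigne \cite{P} proved that one value $W_c$ separates recurrence from
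transience. Integrability in the transient phase is studied in \cite{R,BLPS}, and the transition on
regular trees in \cite{WP}. To our knowledge, no result excluded a whole interval of weights on
which the conductance stays of order one at all scales.

To state the result, let $G$ be the Green function of the operator in the annulus $\{L<|x|<2L\}$.
Let $\eta^a_x$ and $\eta^b_x$ be the total weights of the edges from $x$ to the inside and to the
outside of the annulus, and set
\[ g_L=\ip{\eta^a}{G\eta^b}. \]
This is the effective conductance of the annulus in the environment of the VRJP with wired boundary.
Theorem~\ref{main} gives $W_*\in(0,W_c]$ such that the model is exponentially localized for every
$W<W_*$, while $g_L\to\infty$ in probability for every $W>W_*$. The equality $W_*=W_c$ remains open.

The main step is Theorem~\ref{compare}. It says that, in the recurrent phase, a small decrease of $W$
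divides the mean conductance by a factor that diverges with the scale. The reason is that the current
is carried by points where the mixing field is exceptionally large, and such rare events are
sensitive to a change of weights. This is the principle behind the sharp threshold theorems of
\cite{KKL,T,FS}. Those theorems concern product measures and do not apply here. We replace them by a
logarithmic Sobolev inequality, proved by revealing the field along the trajectory of the VRJP. We
apply it to an auxiliary network whose conductances are linear, rather than quadratic, in the field.

Section~\ref{s:cond} defines the conductance and states two of its properties on finite graphs.
Section~\ref{s:main} contains the results on $\Z^d$, and Section~\ref{s:lsi} the logarithmic Sobolev
inequality. The proofs occupy Sections~\ref{s:props} to~\ref{s:proofmain} and the appendix.

\section{The conductance of the random Schr\"odinger operator}\label{s:cond}

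\subsection{The mixing field and the potential: definition and main properties}

Let $(V,E)$ be a finite connected graph with weights $W_e=W_{ij}>0$; the weights of parallel edges
add up. The VRJP $(Y_t)$ jumps from $i$ to $j$ at rate $W_{ij}L_j(t)$, where
$L_j(t)=1+\int_0^t\mathds{1}_{Y_s=j}\,ds$. Its filtration is denoted by $(\F_t)$.

A \emph{field} is a vector $\psi=e^u\in(0,\infty)^V$. Its \emph{potential} is
$\beta_i=\frac12\sum_jW_{ij}\psi_j/\psi_i$. The mixing measure with root $i_0$ is the probability
measure on $\{u_{i_0}=0\}$ given by
\begin{equation}\label{Q}
\Q^W_{i_0}(du)=(2\pi)^{-\frac{|V|-1}{2}}\,e^{-\sum_ju_j}\,
e^{-\sum_{\{i,j\}\in E}W_{ij}(\cosh(u_i-u_j)-1)}
\Big(\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}W_{ij}e^{u_i+u_j}\Big)^{1/2}du,
\end{equation}
where $\mathcal T$ runs over spanning trees. We write $\E_{i_0}$ for the expectation. The density
factorizes at a cut vertex. The substitution $u\to u-u_j$ shows that
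\begin{equation}\label{root}
\E_{i}[F(\psi)]=\E_{j}[F(\psi)]\qquad\text{if $F\ge0$ is homogeneous of degree one.}
\end{equation}
In particular $\E_i[\psi_j]=1$. From now on we fix a root $\delta$, and write $\E=\E_\delta$,
$U=V\setminus\{\delta\}$ and $\eta_i=W_{i\delta}$. On $\R^U$, let $H=2\beta-W$ and $G=H^{-1}$.

\begin{thmA}[\cite{ST,STZ,SZ,LW}]\label{A}
Let $\psi$ have law $\Q^W_\delta$.
\begin{enumerate}[i)]
\item In the time scale $\sum_i(L_i^2-1)$, the VRJP started at $\delta$ is the mixture of the Markov
processes with jump rates $\frac12W_{ij}\psi_j/\psi_i$. The field $\psi$ is a.s.\ a function of the
trajectory.
\item On $U$ we have $\psi=G\eta$, and $(\beta_i)_{i\in U}$ has law
\[ \nu_U^{W,\eta}(d\beta)=\mathds{1}_{H>0}\Big(\frac2\pi\Big)^{|U|/2}
e^{-\frac12\ip{1}{H1}-\frac12\ip{\eta}{G\eta}+\ip{\eta}{1}}\frac{d\beta}{\sqrt{\det H}}. \]
\item Let $U=S\sqcup T$ and $G^S=(H_{SS})^{-1}$. Then $\beta_S$ has law
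$\nu_S^{W,\eta_S+W_{ST}1}$. Given $\beta_S$, the vector $\beta_T$ has law
$\nu_T^{\check W,\check\eta}$, where
\[ \check W=W_{TT}+W_{TS}G^SW_{ST},\qquad \check\eta=\eta_T+W_{TS}G^S\eta_S. \]
\end{enumerate}
\end{thmA}

In iii), the Schur complement formula gives $G_{TT}=(2\beta_T-\check W)^{-1}$ and
$\psi_T=G_{TT}\check\eta$. The diagonal of $\check W$ only translates $\beta_T$ and plays no role.

Let $\IG(w)$ be the inverse Gaussian law with mean $1$ and variance $1/w$. If $A\sim\IG(w)$, then
$\log A$ has density $e^{-t/2}p_w(t)$, where
\[ p_w(t)=\sqrt{\frac{w}{2\pi}}\,e^{-w(\cosh t-1)}. \]
Since $p_w$ is even,
\begin{equation}\label{sym}
\E[A\,\varphi(A)]=\E[\varphi(1/A)]\qquad\text{for all }\varphi\ge0.
\end{equation}
For $T=\{i\}$, Theorem~\ref{A} iii) says that $\psi_i\sim\IG(\check\eta_i)$ given $\beta_S$.

\begin{thmA}[Poudevigne \cite{P}, Theorem 5 and Jensen's inequality]\label{B}
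If $F\ge0$ is concave and homogeneous of degree one, then $\E[F(\psi)]$ does not decrease when a
weight is increased, or when two adjacent vertices are merged.
\end{thmA}

We record some consequences of Theorem~\ref{A}; the first is the martingale property of \cite{SZ}.
For $S\subset U$, let $\psi^S$ be equal to $G^S(\eta_S+W_{ST}1)$ on $S$ and to $1$ elsewhere. This is
the field of the graph in which $V\setminus S$ is merged into the root.

\begin{lem}\label{basic}
\begin{enumerate}[i)]
\item $\E[\psi\,|\,\beta_S]=\psi^S$.
\item The variable $A=\ip{\eta}{\psi}/\ip{\eta}{1}$ has law $\IG(\ip{\eta}{1})$, and
$\E[\psi_i\,|\,A]=A$ for all $i\in U$.
\item Given $\F_t$, with $Y_t=i$ and $L(t)=L$, the field $(\psi_x/L_x)_{x\in V}$ has law
$\Q_i^{W^L}$ up to a scalar factor, where $W^L_{xy}=W_{xy}L_xL_y$.
\end{enumerate}
\end{lem}

\begin{proof}
i) We have $\E[\psi_T|\beta_S]=1$ and $\psi_S=G^S(\eta_S+W_{ST}\psi_T)$.

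ii) Let $m=\ip{\eta}{1}$ and $\lambda\ge1$. The density of $\nu^{W,\lambda\eta}_U$ with respect to
$\nu^{W,\eta}_U$ is $D=e^{(\lambda-1)m-(\lambda^2-1)mA/2}$. The identity $\E[D]=1$ gives the Laplace
transform of $A$. Moreover $\E[\lambda\psi_iD]=1$ for all $\lambda$ and $i$. Hence $\E[\psi_i|A]$
does not depend on $i$, and so it equals $A$.

iii) Given $\psi$, the likelihood of the path is proportional to
$(\psi_i/\psi_\delta)\,e^{-\sum_{x\in V}\beta_x(L_x^2-1)}$. By \eqref{root}, the first factor moves
the root to $i$. The second replaces $W_{xy}\cosh(u_x-u_y)$ by $W^L_{xy}\cosh(u'_x-u'_y)$, where
$u'=u-\log L$. Finally, $W_{xy}e^{u_x+u_y}=W^L_{xy}e^{u'_x+u'_y}$.
\end{proof}

\subsection{Networks with two terminals}

Suppose now that $\delta$ is obtained by merging two non-adjacent vertices $a$ and $b$, so that
$\eta=\eta^a+\eta^b$ with $\eta^a_i=W_{ia}$ and $\eta^b_i=W_{ib}$. We set $\psi_a=\psi_b=1$.

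\begin{defi}
The conductance between $a$ and $b$ is $g=\ip{\eta^a}{G\eta^b}$.
\end{defi}

This is the effective weight of \cite{P}. Let $v=G\eta^a/\psi$ on $U$, with $v_a=1$ and $v_b=0$. Then
$v$ is harmonic on $U$ for the conductances $W_{ij}\psi_i\psi_j$. For an edge $e$ oriented from $i$ to
$j$, write $\nabla_ev=v_i-v_j$. The current
\[ J_e=W_e\psi_i\psi_j\nabla_ev \]
is a flow from $a$ to $b$ of strength $\sum_i\eta^b_i\psi_iv_i=g$. Thus $g$ is the effective
conductance of this electrical network. Since $g=\sum_i\eta^a_i\psi_i(1-v_i)$, Theorem~\ref{A} i) and
\eqref{root} give
\begin{equation}\label{escape}
\E[g]=\sum_{i\in U}W_{ia}\,\P(\text{the VRJP started at $i$ hits $b$ before $a$}).
\end{equation}

\begin{prop}\label{russo}
For every edge $e$ and either endpoint $i$ of $e$,
\[ \frac{\partial\,\E[g]}{\partial W_e}=\E\big[\psi_i(\nabla_ev)^2\big],\qquad
\E\Big[\frac{J_e^2}{\psi_i^2}\Big]\le\E[J_e^2]\le W_e(1+W_e)\frac{\partial\,\E[g]}{\partial W_e}. \]
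\end{prop}

The derivative equals $\E_i[(\nabla_ev)^2]$, with $|\nabla_e v|\le1$. It is therefore continuous in
the weights.

\begin{prop}\label{var}
On every network with two terminals, $\Var(g)\le\frac12\E[g]$.
\end{prop}

Both propositions are proved in Section~\ref{s:props}.

\section{The metal--insulator transition on $\Z^d$}\label{s:main}

\subsection{The model in infinite volume}

Let $d\ge3$ and give the weight $W$ to each edge of $\Z^d$. We write $|x|$ for the sup norm and
$B_n=\{|x|<n\}$. For a finite set $U\subset\Z^d$, the wired graph is obtained by merging
$\Z^d\setminus U$ into $\delta$. Its field is denoted by $\psi^U$.

\begin{thmA}[\cite{SZ,P}]\label{C}
The potentials of the wired graphs are the restrictions of one potential $(\beta_x)_{x\in\Z^d}$. The
fields $\psi^{B_n}$ converge a.s.\ to a stationary ergodic field $\psi^\infty$. Either
$\psi^\infty\equiv0$ a.s.\ and the VRJP is recurrent, or $\psi^\infty>0$ everywhere a.s.\ and the VRJP
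is transient. There is $W_c\in(0,\infty)$ such that the first case holds for $W<W_c$ and the second
for $W>W_c$. The time-changed VRJP started at $0$ is a mixture of Markov processes with rates
$\frac12We^{u_y-u_x}$, where $u$ is the limit in law of the fields with root $0$ on the wired boxes.
\end{thmA}

We measure localization by
\[ \theta_n(W)=\E\Big[\sqrt{\psi^{B_n}_0}\,\Big]\in(0,1). \]
This is non-increasing in $n$ and non-decreasing in $W$. It tends to $0$ if and only if the VRJP is
recurrent.

For integers $r\ge0$ and $R\ge r+2$, let $g(r,R)$ be the conductance of the network with
$U=\{r<|x|<R\}$, in which $\{|x|\le r\}$ is merged into $a$ and $\{|x|\ge R\}$ into $b$. We write
$\bar g_W(r,R)$ for its mean, and $g_L=g(L,2L)$.

\subsection{The sharp threshold}

\begin{thm}\label{main}
Let $d\ge3$. There exists $W_*\in(0,W_c]$ with the following properties.
\begin{enumerate}[i)]
\item If $W<W_*$, there are $c,C>0$ such that, for all $L\ge2$ and $x\in\Z^d$,
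\[ \E[g_L]\le Ce^{-cL},\qquad \E[e^{u_x/2}]\le Ce^{-c|x|}. \]
In particular, the VRJP is a mixture of positive recurrent Markov processes.
\item If $W=W_*$, then $\inf_{L\ge2}\E[g_L]>0$.
\item If $W>W_*$, then $\E[g_L]\to\infty$ and $g_L/\E[g_L]\to1$ in quadratic mean.
\end{enumerate}
\end{thm}

\begin{coro}\label{cor}
There is at most one weight at which $(\E[g_L])_L$ has a limit point in $(0,\infty)$. If
$\liminf_L\E[g_L]<\infty$ at some weight, then the model is exponentially localized at all smaller
weights.
\end{coro}

Scaling theory predicts a finite conductance at the critical point. If this holds at $W_c$, even along
a subsequence, then Corollary~\ref{cor} gives $W_*=W_c$. We have not proved it. Thus
Theorem~\ref{main} leaves open the existence of weights at which the conductance diverges although the
VRJP is recurrent.

Theorem~\ref{main} is deduced from the following comparison between two nested annuli.

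\begin{thm}\label{compare}
Let $0<W_0<W_1<W_2$. There is a constant $C$, depending only on these three numbers, with the
following property. If $n\ge1$, $r+n\le r'$, $r'+2\le R'$ and $R'+n\le R$, then
\[ \bar g_{W_0}(r,R)\le\frac{C}{\log(1/\theta_n(W_1))}\;\bar g_{W_2}(r',R'). \]
\end{thm}

Recurrence at $W_1$ is enough to make the prefactor tend to $0$ as $n\to\infty$. No rate of decay of
$\theta_n$ is needed.

\section{A logarithmic Sobolev inequality}\label{s:lsi}

We return to a finite connected graph, with parallel edges merged. To each edge $e=\{i,j\}$ we attach
a one-parameter deformation of the field. It is a variant of the two-point reduction of \cite{P}.

Let $S=V\setminus\{i,j\}$, and let $\psi$ be a field with potential $\beta$. The matrix
$(2\beta-W)_{SS}$ is positive definite. Let $h^i$ be the solution of $(2\beta-W)h=0$ on $S$ with
$h_i=1$ and $h_j=0$, and define $h^j$ symmetrically. These vectors are non-negative, and
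$\psi=\psi_ih^i+\psi_jh^j$. The \emph{$e$-line} of $\psi$ is the family of fields
\[ \psi^t=e^{-t/2}h^i+e^{t/2}h^j,\qquad t\in\R. \]
All of them have the same potential on $S$. Hence they share the same $h^i$, the same $h^j$, and the
same effective weight
\[ w_e=\sum_xW_{ix}h^j_x=\sum_xW_{jx}h^i_x\ \ge\ W_e. \]

Apply Theorem~\ref{A} iii) with root $i$ and $T=\{j\}$. Given $\beta_S$, we get $\psi=h^i+Ah^j$ with
$A\sim\IG(w_e)$. Therefore, for $F\ge0$ homogeneous of degree one,
\begin{equation}\label{line}
\E[F(\psi)]=\mathbf E_e\int_\R F(\psi^t)\,p_{w_e}(t)\,dt,
\end{equation}
where $\mathbf E_e$ integrates $\beta_S$ against $\nu_S^{W,\,W_{Si}+W_{Sj}}$. This law does not depend
on $W_e$. Neither do the functions $h^i$, $h^j$ and $w_e-W_e$ of $\beta_S$.

Write $\Ent(X)=\E[X\log X]-\E[X]\log\E[X]$.

\begin{thm}\label{lsi}
Assume that $W_e\ge W_0>0$ for all $e$. Let $(\xi_k)$ be finitely many bounded $C^1$ functions of the
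field, and let $(\Gamma_e)_{e\in E}$ be non-negative functions of the field, all homogeneous of degree
zero. Suppose that, along every $e$-line,
\begin{equation}\label{hyp}
\sum_k\big(\partial_t\xi_k(\psi^t)\big)^2\le\Gamma_e(\psi^t),\qquad
\Gamma_e(\psi^t)\le e^{2|t-t'|}\,\Gamma_e(\psi^{t'}).
\end{equation}
Then, with a constant $C$ that depends only on $W_0$,
\[ \sum_k\Ent(\xi_k^2)\le C\sum_{e\in E}W_e\,\E\Big[\frac{\Gamma_e}{w_e^2}\Big]. \]
\end{thm}

\section{Proof of Propositions \ref{russo} and \ref{var}}\label{s:props}

\subsection{Proof of Proposition \ref{russo}}

In Theorem~\ref{A} iii), the vector $\check\eta$ is linear in $\eta$, so it splits as
$\check\eta^a+\check\eta^b$. We have
\begin{equation}\label{schur}
g=\ip{\eta_S^a}{G^S\eta_S^b}+\ip{\check\eta^a}{G_{TT}\check\eta^b},\qquad
(\psi v)_T=G_{TT}\check\eta^a.
\end{equation}

\emph{Conditioning outside one vertex.} Let $T=\{i\}\subset U$ and let $e$ go from $i$ to $j$. Given
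$\beta_S$, the value $v_i=\check\eta^a_i/\check\eta_i$ is fixed and $\psi_i\sim\IG(\check\eta_i)$.
Solving the equations for $G\eta$ and $G\eta^a$ on $S$ gives
\[ \psi_j=\alpha+k\psi_i,\qquad \psi_jv_j=\alpha'+k\psi_iv_i, \]
where $\alpha,\alpha',k$ are functions of $\beta_S$. So $J_e/\psi_i=W_e(\alpha v_i-\alpha')$ is a
function of $\beta_S$. Since $\E[\psi_i^2|\beta_S]\ge1$, we get $\E[J_e^2/\psi_i^2]\le\E[J_e^2]$. This
inequality is trivial when $i$ is a terminal.

Suppose moreover that $j=a$; the case $j=b$ is symmetric. The second term of $g$ in \eqref{schur} has
conditional mean $\check\eta_i^a\check\eta_i^b/(\check\eta_i^a+\check\eta_i^b)$. The weight $W_e$
appears only as an additive term in $\check\eta_i^a$, and does not affect the law of $\beta_S$. The
derivative of the conditional mean is therefore $(1-v_i)^2=(\nabla_ev)^2$. Also
$\E[J_e^2|\beta_S]=W_e^2(1+1/\check\eta_i)(\nabla_ev)^2$, with $\check\eta_i\ge W_e$. This proves the
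proposition for such edges.

\emph{Conditioning outside two vertices.} Let now $e$ go from $i$ to $j$, with $T=\{i,j\}\subset U$.
We work conditionally on $\beta_S$, whose law does not depend on $W_e$. Write $K=G_{TT}$,
$n=\check\eta$ and $w=\check W_{ij}$. The weight $W_e$ appears only as an additive term in $w$.

If $n_in_j=0$, then $v_i=v_j$ and $\E[g|\beta_S]$ does not depend on $w$, so there is nothing to
prove. Otherwise, set
\[ \pi_k=\frac{\check\eta^a_k}{n_k},\quad \Delta=\pi_i-\pi_j,\quad \gamma=n_in_jK_{ij},\quad
c=\frac{n_in_j}{n_i+n_j},\quad A=\frac{n_i\psi_i+n_j\psi_j}{n_i+n_j}. \]
The $2\times2$ matrix $K$ satisfies $K_{ij}=w\det K$. Expanding $\psi_T=Kn$ and
$(\psi v)_T=K\check\eta^a$ gives
\[ \psi_i\psi_j=(n_in_j+w\ip{n}{Kn})\det K,\qquad \psi_i\psi_j\nabla_ev=n_in_j\Delta\det K. \]
Together with \eqref{schur}, this yields
\begin{equation}\label{two}
g=\ip{\eta_S^a}{G^S\eta_S^b}+\sum_{k\in T}n_k\pi_k(1-\pi_k)\psi_k+\gamma\Delta^2,\qquad
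J_e=\frac{W_e}{w}\gamma\Delta,\qquad \nabla_ev=\frac{c\,\Delta}{c+wA}.
\end{equation}

It remains to find the law of $\gamma$. It is the conductance of a path from $a$ to $b$ whose three
edges have weights $n_i,w,n_j$. Consider this path with $a$ and $b$ not merged, and with root $b$. By
\eqref{Q}, $\psi_a$ is a product of independent variables with laws $\IG(n_i)$, $\IG(w)$ and
$\IG(n_j)$. By Theorem~\ref{A} iii), $\log\psi_a$ has density $e^{-t/2}\E[p_\gamma(t)]$. This density
determines the law of $\gamma$, by uniqueness of Laplace transforms. Hence the law of $\gamma$ does not
depend on the order of the three edges.

Put them in the order $n_i,n_j,w$, and apply Theorem~\ref{A} iii) to the two inner vertices in turn.
We obtain
\[ \gamma\overset{law}{=}\frac{wcA_1}{w+cA_1}A_2,\qquad A_1\sim\IG(n_i+n_j),\qquad
A_2\sim\IG(w+cA_1)\ \text{ given }A_1. \]
Let $\chi=\E[(cA_1/(w+cA_1))^2]$. By \eqref{two},
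\[ \frac{\partial}{\partial W_e}\E[g|\beta_S]=\Delta^2\chi,\qquad
\E[J_e^2|\beta_S]\le W_e^2\Big(1+\frac1w\Big)\Delta^2\chi. \]
On the other hand, Lemma~\ref{basic} ii) and \eqref{sym} give
\[ \E[\psi_i(\nabla_ev)^2|\beta_S]=\Delta^2\,\E\Big[A_1\Big(\frac{c}{c+wA_1}\Big)^2\Big]=\Delta^2\chi. \]
We conclude by integrating over $\beta_S$ and using $w\ge W_e$. Differentiation under the expectation
is allowed because $\Delta^2\chi\le1$.\qed

\subsection{Proof of Proposition \ref{var}}

Run the VRJP from $\delta$, and define
\[ q_i=\frac12\sum_{e=\{i,j\}}W_e\frac{\psi_j}{\psi_i}(\nabla_ev)^2,\qquad
Z_t=\sum_{i\in V}q_i\,(L_i(t)^2-1). \]
For $i=\delta$, the sum runs over all edges at $a$ or $b$. Let
$\tau_s=\inf\{t:L_\delta(t)^2>1+s\}$. Given $\psi$, the Markov process of Theorem~\ref{A} i) has the
following two properties.
\begin{itemize}
\item Its invariant measure is $(\psi_i^2)$. So $Z_{\tau_s}$ has mean $s\sum_i\psi_i^2q_i=sg$.
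\item On $U$, its generator maps $v^2$ to $q$. So, from $i\in U$, the mean increase of $Z$ before
hitting $\delta$ is $v_i-v_i^2\le\frac14$.
\end{itemize}

Let $\Phi(L)$ be the mean conductance for the weights $W^L$, and let $\Phi_t=\Phi(L(t))$. Replacing
$(W,\psi)$ by $(W^L,L_\delta\psi/L)$ multiplies all the conductances $W_{xy}\psi_x\psi_y$ by
$L_\delta^2$, and leaves $v$ unchanged. By Lemma~\ref{basic} iii), it follows that
\[ M_s:=\E[g|\F_{\tau_s}]=\frac{\Phi_{\tau_s}}{1+s}. \]
When $Y_t=i$, the same lemma, Proposition~\ref{russo} and \eqref{root} give
\[ L_i\frac{\partial\Phi}{\partial L_i}
=\sum_{e=\{i,j\}}W^L_e\,\E\Big[\frac{\psi_j/L_j}{\psi_i/L_i}(\nabla_ev)^2\,\Big|\,\F_t\Big]
=2L_i^2\,\E[q_i|\F_t]. \]
In other words, $\frac{d}{dt}\Phi_t=\E[\frac{d}{dt}Z_t\,|\,\F_t]\ge0$.

Fix $h\in(0,1)$ and let $D=\Phi_{\tau_{s+h}}-\Phi_{\tau_s}$, so that $\E[D]=h\E[g]$. Since
$g\le\ip{\eta}{\psi}$, the variables $g$, $D$ and $g^*=\sup_t\E[g|\F_t]$ are square integrable. On
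$\{\tau_s\le t<\tau_{s+h}\}$, the two properties above give
\[ \E[\Phi_{\tau_{s+h}}-\Phi_t|\F_t]=\E[Z_{\tau_{s+h}}-Z_t|\F_t]\le\tfrac14+hg^*. \]
Hence
\[ \E[D^2]=2\,\E\int_{\tau_s}^{\tau_{s+h}}(\Phi_{\tau_{s+h}}-\Phi_t)\,d\Phi_t
\le\frac h2\E[g]+2h\|g^*\|_2\|D\|_2. \]
It follows that $\E[D^2]\le\frac h2\E[g]+O(h^{3/2})$, uniformly in $s$.

The martingale $M$ starts at $\E[g]$ and converges to $g$ in quadratic mean. Its increments satisfy
$\E[(M_{s+h}-M_s)^2]\le\E[D^2]/(1+s+h)^2$. Summing over $s=0,h,2h,\dots$ gives
$\Var(g)\le\frac12\E[g]+O(\sqrt h)$, and we let $h\to0$.\qed

\section{Proof of Theorem \ref{lsi} and Theorem \ref{compare}}

\subsection{Proof of Theorem \ref{lsi}}

We follow the martingale approach to logarithmic Sobolev inequalities \cite{CHL}, in the filtration of
the VRJP. Constants depend only on $W_0$.

By Lemma~\ref{basic} iii), $\E[\xi_k^2|\F_t]=m_k(Y_t,L(t))$, where $m_k(i,L)$ is $C^1$ in $L$. We may
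assume that $\xi_k\not\equiv0$, and then $m_k>0$. This bounded martingale converges to $\xi_k^2$. Apply
Dynkin's formula to $m_k\log m_k$. Since $m_k$ has no drift, and since
$y\log(y/x)-y+x\le(y-x)^2/x$, we get
\begin{equation}\label{dynkin}
\sum_k\Ent(\xi_k^2)\le\E\int_0^\infty\sum_{j}W_{Y_tj}L_j(t)\,I(Y_t,j,L(t))\,dt,
\end{equation}
where
\[ I(i,j,L)=\sum_k\frac{(m_k(j,L)-m_k(i,L))^2}{m_k(i,L)}. \]

Fix $L$ and $e=\{i,j\}$. The map $\psi\mapsto\psi/L$ sends the $e$-lines for $W$ to the $e$-lines for
$W^L$, up to scalar factors. It translates the parameter by $-\log(L_j/L_i)$, and changes the effective
weight to $w=L_iL_jw_e\ge W_0$. Call the new parameter $s$, and regard $\xi_k$ and $\Gamma_e$ as
functions of $s$ on each line. By \eqref{line} for the weights $W^L$,
\[ m_k(i,L)=\mathbf E\int\xi_k(s)^2e^{-s/2}p_w(s)\,ds,\qquad
m_k(j,L)=\mathbf E\int\xi_k(s)^2e^{s/2}p_w(s)\,ds, \]
with the same expectation $\mathbf E$ over lines. The difference of these two quantities is
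\[ \mathbf E\int\big(\xi_k(s)^2-\xi_k(-s)^2\big)\sinh(s/2)\,p_w(s)\,ds. \]
We have $\mathbf E\int(\xi_k(s)+\xi_k(-s))^2e^{-|s|/2}p_w(s)\,ds\le4m_k(i,L)$. The Cauchy--Schwarz
inequality therefore gives
\[ I(i,j,L)\le4\,\mathbf E\int\sum_k\big(\xi_k(s)-\xi_k(-s)\big)^2e^{|s|/2}\sinh^2(s/2)\,p_w(s)\,ds. \]

By \eqref{hyp}, the sum over $k$ is at most $4s^2e^{2|s|}\Gamma_e(0)$. For $w\ge W_0$,
\[ \int s^4e^{4|s|}p_w(s)\,ds\le\frac{C}{w^2},\qquad \int e^{-5|s|/2}p_w(s)\,ds\ge\frac1C. \]
The first bound gives $I(i,j,L)\le C\,\mathbf E[\Gamma_e(0)/w^2]$. The second, with \eqref{hyp}, gives
$\Gamma_e(0)\le C\int\Gamma_e(s)e^{-s/2}p_w(s)\,ds$. Thus, on $\{Y_t=i\}$,
\[ I(i,j,L(t))\le\frac{C}{(L_i(t)L_j(t))^2}\,\E\Big[\frac{\Gamma_e}{w_e^2}\,\Big|\,\F_t\Big]. \]

Insert this in \eqref{dynkin} and group the two orientations of each edge. Since
\[ (\mathds{1}_{Y_t=i}L_j+\mathds{1}_{Y_t=j}L_i)\,dt=d(L_iL_j), \]
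we obtain
\[ \sum_k\Ent(\xi_k^2)\le C\sum_{e=\{i,j\}}W_e\,
\E\Big[\frac{\Gamma_e}{w_e^2}\int_{t=0}^{\infty}\frac{d(L_iL_j)}{(L_iL_j)^2}\Big]. \]
The inner integral is at most $1$.\qed

\subsection{Proof of Theorem \ref{compare}}

Let $\psi$ be the field of the wired graph on $U=\{r<|x|<R\}$, with weight $W$. Let
$U'=\{r'<|x|<R'\}$, and let $E'$ be the set of edges of $\Z^d$ with an endpoint in $U'$. Orient each
$e\in E'$, and call its initial vertex $e^-$. Note that $e^-+B_n\subset U$. Define
\begin{equation}\label{Psi}
\Psi(\psi)=\min_f\sum_{e\in E'}\frac{(\nabla_ef)^2}{1/\psi_\delta+1/\psi_{e^-}},\qquad
\xi_e=\frac{\nabla_ef}{1+\psi_\delta/\psi_{e^-}}.
\end{equation}
The minimum is over functions equal to $1$ on $\{|x|\le r'\}$ and to $0$ on $\{|x|\ge R'\}$, and $\xi$
is evaluated at the minimizer. We have $|\xi_e|\le1$. When $\psi_\delta=1$,
\begin{equation}\label{energy}
\Psi=\sum_{e\in E'}\xi_e^2\Big(1+\frac1{\psi_{e^-}}\Big)\le|E'|.
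\end{equation}
Set
\[ P(W)=\E[\Psi],\qquad X(W)=\sum_{e\in E'}\E[\xi_e^2]. \]
Since $\Psi$ is bounded and does not involve the weights, \eqref{Q} shows that $\E[\Psi]$ is a smooth
function of all the weights. Constants below depend only on $W_0,W_1,W_2$.

\medskip
\emph{Step 1. For $W\in[W_0,W_2]$,}
\begin{equation}\label{step1}
0\le\sum_{e\in E'}\Ent(\xi_e^2)\le CP'(W).
\end{equation}

Replace each $e\in E'$ by two edges in series, with conductances $\psi_\delta$ and $\psi_{e^-}$. Let
$\cE_\psi$ be the Dirichlet form of the resulting network; it is linear in $\psi$. Then $\Psi$ is the
minimum of $\cE_\psi$ under the boundary conditions above. In particular, $\Psi$ is concave and
homogeneous of degree one. Moreover, $\xi_e$ is the increment of the minimizer across the half of $e$
that has conductance $\psi_\delta$.

Fix any edge $\ell=\{i,j\}$ of the wired graph, and an $\ell$-line $\psi^t=xh^i+yh^j$, where
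$x=e^{-t/2}$ and $y=e^{t/2}$. Let $f^t$ be the minimizer of $\cE_{\psi^t}$. The form
$\cE_{h^i}+\cE_{h^j}$ is positive definite on functions with zero boundary values. Choose an
orthonormal basis $(\phi_k)$ for it, in which $\cE_{h^i}$ is diagonal with entries $\lambda_k\in[0,1]$.
Put
\[ \rho_k=\cE_{h^i}(f^0,\phi_k)=-\cE_{h^j}(f^0,\phi_k),\qquad D_k(t)=\lambda_kx+(1-\lambda_k)y. \]
For real coefficients $(\alpha_k)$,
\[ \cE_{\psi^t}\Big(f^0+\sum_k\alpha_k\phi_k\Big)
=\cE_{\psi^t}(f^0)+2(x-y)\sum_k\rho_k\alpha_k+\sum_kD_k\alpha_k^2. \]
The minimum is reached at $\alpha_k=(y-x)\rho_k/D_k$, and then $\partial_t\alpha_k=\rho_k/D_k^2$.
Hence
\begin{equation}\label{explicit}
\Psi(\psi^t)=\cE_{\psi^t}(f^0)-\sum_k\rho_k^2\frac{(y-x)^2}{D_k(t)},\qquad
\cE_{\psi^t}(\partial_tf^t)=\sum_k\frac{\rho_k^2}{D_k(t)^3}.
\end{equation}

Define $\Gamma_\ell(\psi^t)=\cE_{\psi^t}(\partial_tf^t)/\psi^t_\delta$. Keeping only the half-edges of
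conductance $\psi^t_\delta$ gives the first condition in \eqref{hyp}. The second holds because
$\log D_k$ and $\log\psi^t_\delta$ are $\frac12$-Lipschitz in $t$. By \eqref{line}, and since
$w_\ell\ge W_0$,
\begin{equation}\label{upper}
\E\Big[\frac{\Gamma_\ell}{w_\ell^2}\Big]
=\mathbf E_\ell\Big[\sum_k\frac{\rho_k^2}{w_\ell^2}\int\frac{p_{w_\ell}(t)}{D_k(t)^3}\,dt\Big]
\le C\,\mathbf E_\ell\Big[\sum_k\frac{\rho_k^2}{w_\ell^2}\Big].
\end{equation}

We now compare this with the derivative of $\E[\Psi]$. Let $z=y-x=2\sinh(t/2)$ and
$\sigma_k=\lambda_k(1-\lambda_k)\le\frac14$. Then
\[ D_k(t)+D_k(-t)=2\frac{dz}{dt},\qquad D_k(t)D_k(-t)=1+\sigma_kz^2,\qquad \cosh t-1=\frac{z^2}{2}. \]
Symmetrize in $t$ and change variables to $z$. With $N$ a standard Gaussian variable, we get
\[ \int\frac{z^2}{D_k(t)}\,p_w(t)\,dt=\E_N\Big[\frac{N^2}{w+\sigma_kN^2}\Big]. \]
The integral of $\cE_{\psi^t}(f^0)$ against $p_w$ does not depend on $w$, since
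$\int xp_w=\int yp_w=1$. In \eqref{line}, the weight $W_\ell$ appears only as an additive term in
$w_\ell$. So \eqref{explicit} and Fatou's lemma give
\begin{equation}\label{lower}
\frac{\partial\,\E[\Psi]}{\partial W_\ell}
\ge\mathbf E_\ell\Big[\sum_k\rho_k^2\,\E_N\frac{N^2}{(w_\ell+N^2/4)^2}\Big]
\ge\frac1C\,\mathbf E_\ell\Big[\sum_k\frac{\rho_k^2}{w_\ell^2}\Big].
\end{equation}
Finally, $\sum_\ell W_\ell\,\partial\E[\Psi]/\partial W_\ell=WP'(W)$. Thus \eqref{step1} follows from
Theorem~\ref{lsi}, \eqref{upper} and \eqref{lower}.

\medskip
\emph{Step 2. Let $\theta=\theta_n(W_1)$ and $K=\frac12\log(1/\theta)$. Then}
\begin{equation}\label{step2}
\int_{W_0}^{W_1}X(W)\,dW\le\frac CK\,P(W_1).
\end{equation}

Let $W\in[W_0,W_1]$ and $e\in E'$. Lemma~\ref{basic} i) with $S=e^-+B_n$ gives
$\E[\sqrt{\psi_{e^-}}]\le\theta_n(W)\le\theta$. Hence the event
$\mathcal A_e=\{\psi_{e^-}\ge\theta\}$ has probability at most $\sqrt\theta=e^{-K}$. The entropy
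inequality gives
\[ K\,\E[\xi_e^2\mathds{1}_{\mathcal A_e}]
\le\Ent(\xi_e^2)+\E[\xi_e^2]\log\E\big[e^{K\mathds{1}_{\mathcal A_e}}\big]
\le\Ent(\xi_e^2)+\E[\xi_e^2]. \]
By \eqref{energy}, $X\le P$ and $\sum_e\E[\xi_e^2\mathds{1}_{\mathcal A_e^c}]\le\theta P$. Since
$K\theta\le1$, Step 1 yields $KX\le CP'+2P$. We integrate this, using that $P$ is non-negative and
non-decreasing.

\medskip
\emph{Step 3. We have}
\begin{equation}\label{step3}
P(W_1)\le\frac{\bar g_{W_2}(r',R')}{W_2-W_1}.
\end{equation}

By concavity of $\Psi$ and Lemma~\ref{basic} i), $P(W)\le\E[\Psi(\psi^{U'})]$. Let $v'$ be the harmonic
function of the network on $U'$, whose edge set is $E'$. Use it as a test function in \eqref{Psi}. By
Proposition~\ref{russo},
\[ P(W)\le\sum_{e\in E'}\E\big[\psi^{U'}_{e^-}(\nabla_ev')^2\big]=\frac{d}{dW}\bar g_W(r',R'). \]
Integrating over $[W_1,W_2]$, where $P\ge P(W_1)$, gives \eqref{step3}.

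\medskip
\emph{Step 4. Conclusion.} Write $\bar g(W)=\bar g_W(r,R)$, and let $J$ be the current of the network
on $U$. It is a flow of strength $g(r,R)$. The minimizer $f$ of \eqref{Psi} equals $1$ at $a$ and $0$
at $b$, and its gradient vanishes outside $E'$. Therefore
\[ g(r,R)=\sum_{e\in E'}J_e\nabla_ef=\sum_{e\in E'}\xi_e\Big(J_e+\frac{J_e}{\psi_{e^-}}\Big). \]
The Cauchy--Schwarz inequality and Proposition~\ref{russo} give
\[ \bar g(W)^2\le4W(1+W)\,X(W)\,\bar g'(W). \]
So $1\le C\sqrt{X}\sqrt{\bar g'/\bar g^2}$ on $[W_0,W_1]$. Integrate, and apply the Cauchy--Schwarz
inequality once more:
\[ (W_1-W_0)^2\le C\int_{W_0}^{W_1}X\,dW\int_{W_0}^{W_1}\frac{\bar g'}{\bar g^2}\,dW
\le\frac{C}{\bar g(W_0)}\int_{W_0}^{W_1}X\,dW. \]
The theorem follows from \eqref{step2} and \eqref{step3}.\qed

\section{Proof of Theorem \ref{main}}\label{s:proofmain}

We start with two elementary bounds. By the Cauchy--Schwarz inequality,
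$\E[g]^2\le\E[g\wedge1]\,\E[g+g^2]$. Hence, by Proposition~\ref{var},
\begin{equation}\label{PZ}
\E[g\wedge1]\ge\frac{\E[g]}{\E[g]+3/2}.
\end{equation}

Next, the Green function increases with the domain. In the annulus $\{r<|x|<R\}$ we therefore have
$(G\eta^b)_y\le\psi^{B_R}_y$. If $|y|=r+1$, then $y+B_{R-r-1}\subset B_R$. By Lemma~\ref{basic} i) and
subadditivity of the square root, for $r\ge1$,
\begin{equation}\label{half}
\E\big[\sqrt{g(r,R)}\,\big]\le C_d\sqrt W\,r^{d-1}\,\theta_{R-r-1}(W).
\end{equation}

Let $\kappa(w)=\E[\sqrt A]$ for $A\sim\IG(w)$. The change of variables $z=2\sinh(t/2)$ gives
\begin{equation}\label{kappa}
\kappa(w)=\E_N\Big[\Big(1+\frac{N^2}{4w}\Big)^{-1/2}\Big].
\end{equation}
So $\kappa$ increases strictly from $0$ to $1$.

We need a finite-volume criterion in the spirit of \cite{ASFH}, with a threshold that does not depend
on the scale. It is proved in the appendix.

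\begin{lem}\label{crit}
For every integer $\lambda\ge2$ there is $\varepsilon_\lambda>0$, depending only on $\lambda$ and $d$,
with the following property. If $\bar g_W(r,\lambda r)<\varepsilon_\lambda$ for some $r\ge2$, then
$\theta_n(W)$ decays exponentially in $n$.
\end{lem}

\begin{lem}\label{trans}
If the VRJP is transient, then $g_L\to\infty$ in probability.
\end{lem}

\begin{proof}
The law of $\psi^{B_n}_x$ is a mixture of inverse Gaussian laws. By \eqref{sym},
\[ \E\big[\psi_x^{B_n};\ \psi_x^{B_n}>M\big]=\P\big(\psi_x^{B_n}<1/M\big). \]
Since $\psi^\infty_x>0$, the martingale $(\psi^{B_n}_x)_n$ is uniformly integrable, a fact due to
Rapenne \cite{R}. So $\psi^{B_n}=\E[\psi^\infty|\beta_{B_n}]$ and $\E[\psi^\infty_x]=1$.

Let $m_L$ be the average of $\psi^{B_{2L}}$ over $T=\{|x|\le L\}$. By the ergodic theorem,
$\E|m_L-1|\to0$. Now condition on $\beta_S$, where $S=B_{2L}\setminus T$. In Theorem~\ref{A} iii) we
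then have $\ip{\check\eta}{1}=g_L$. Lemma~\ref{basic} ii) and Jensen's inequality give
$\E[\sqrt{m_L}]\le\E[\kappa(g_L)]$. Hence $\E[\kappa(g_L)]\to1$, which proves the lemma.
\end{proof}

We can now prove Theorem~\ref{main}. Define
\[ W_*=\sup\{W>0:\ \theta_n(W)\text{ decays exponentially in }n\}. \]
By \eqref{escape}, $\bar g_W(2,4)\le C_dW$, so Lemma~\ref{crit} gives $W_*>0$. Theorem~\ref{C} gives
$W_*\le W_c$.

\medskip
i) Let $W<W_*$. By monotonicity, $\theta_n(W)$ decays exponentially. So does $\E[g_L]$, by \eqref{PZ},
\eqref{half} and the inequality $g\wedge1\le\sqrt g$.

Let $x\ne0$. In a large wired box with root $0$, merge all the vertices outside $B_{|x|}$.
Theorem~\ref{B}, applied to $F=\sqrt{\psi_0\psi_x}$, gives $\E_0[e^{u_x/2}]\le\theta_{|x|}(W)$. This
bound passes to $\Z^d$ by Fatou's lemma. Hence $\sum_xe^{u_x/2}<\infty$ a.s. The conductances
$We^{u_x+u_y}$ and the invariant measure $e^{2u_x}$ are therefore summable.

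\medskip
ii) Suppose that $\E[g_L]<\varepsilon_2$ at $W_*$ for some $L\ge2$. By continuity, the same holds at
some $W>W_*$. By Lemma~\ref{crit}, this contradicts the definition of $W_*$.

\medskip
iii) Let $W>W_*$. If the VRJP is transient at $W$, then $\E[g_L]\to\infty$ by Lemma~\ref{trans}.

Otherwise, choose $W_*<W_0<W_1<W$. Then $\theta_n(W_1)\le\theta_n(W)\to0$. By Lemma~\ref{crit},
$\bar g_{W_0}(r,8r)\ge\varepsilon_8$ for all $r\ge2$. For large $L$, apply Theorem~\ref{compare} with
\[ W_2=W,\qquad r=n=\lfloor L/2\rfloor,\qquad R=8r,\qquad (r',R')=(L,2L). \]
It gives
\[ \E[g_L]\ge\frac{\varepsilon_8}{C}\log\frac1{\theta_{\lfloor L/2\rfloor}(W_1)}\longrightarrow\infty. \]

In both cases, Proposition~\ref{var} gives $\Var(g_L/\E[g_L])\le1/(2\E[g_L])\to0$.\qed

\appendix
\section{Proof of Lemma \ref{crit}}

We drop $W$ from the notation, and set $\Theta(r,R)=\E[\kappa(g(r,R))]$. By Theorem~\ref{A} iii),
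$\Theta(r,R)$ is the mean of $\sqrt{\psi_a\psi_b}$ on the annulus with $a$ and $b$ not merged. In
particular $\theta_R=\Theta(0,R)$. By Theorem~\ref{B}, $\Theta$ does not decrease when the annulus is
replaced by a sub-annulus. Merging the connected sphere $\{|x|=s\}$ creates a cut vertex, so
\begin{equation}\label{sub}
\Theta(r,R)\le\Theta(r,s)\,\Theta(s,R),\qquad r+2\le s\le R-2.
\end{equation}
By \eqref{kappa}, with universal constants,
\begin{equation}\label{kb}
c\,(w\wedge1)\le\kappa(w)\le C\sqrt w\,\big(1+\log_+(1/w)\big),\qquad \kappa(w)\le Cw^{1/4}.
\end{equation}

\emph{Decay faster than any power.} Here constants depend only on $d$ and $\lambda$. Let
$F(r)=\bar g(r,\lambda r)$. For $s\ge r$, cover the cube $\{|x|\le s\}$ by at most $C(s/r)^d$
translates of $\{|x|\le r\}$ contained in it. An edge that leaves the large cube also leaves one of the
small cubes. A path that reaches $\{|x|\ge s+\lambda r\}$ while avoiding the large cube also reaches
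distance $\lambda r$ from the centre of that small cube while avoiding it. So \eqref{escape} gives
\[ \bar g(s,s+\lambda r)\le C(s/r)^dF(r). \]

The annulus with radii $16r$ and $16\lambda r$ contains eight consecutive annuli of width $\lambda r$.
By \eqref{sub}, \eqref{kb} and Jensen's inequality,
\[ \Theta(16r,16\lambda r)\le\big(CF(r)^{1/4}\big)^8. \]
With \eqref{PZ} and \eqref{kb}, this gives $F(16r)\le C_1F(r)^2$ as soon as $F(r)$ is small enough. We
may take $C_1\ge1$. If $\varepsilon_\lambda$ is small and $F(r)<\varepsilon_\lambda$, induction gives
$C_1F(16^kr)\le2^{-2^k}$ for all $k$. Since
\[ \theta_{16^k\lambda r}\le\Theta(16^kr,16^k\lambda r)\le CF(16^kr)^{1/4}, \]
we get in particular $\liminf_nn^d\theta_n=0$.

\emph{Exponential decay.} Constants may now depend on $W$. By \eqref{kb}, applied separately for
$w\ge e^{-4n}$ and $w<e^{-4n}$, we have $\kappa(w)\le C(n\sqrt w+e^{-n})$. So \eqref{sub} and
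\eqref{half} give, for $n\ge2$,
\[ \theta_{2n+1}\le\theta_n\,\Theta(n,2n+1)\le C\theta_n\,(n^d\theta_n+e^{-n}). \]
For $C_2$ large enough, the sequence $s_n=C_2n^d(\theta_n+e^{-n})$ therefore satisfies
$s_{2n+1}\le s_n^2$. Choose $n_0\ge2$ with $s_{n_0}\le\frac12$. Then $\theta_n\le2^{-2^k}$ for
$n=2^k(n_0+1)-1$. Since $\theta_n$ is non-increasing, it decays exponentially.\qed

\end{document}
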